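\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Lv}{\mathcal L}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Bounded holomorphic functions and H\"older boundaries]{Bounded holomorphic functions on pseudoconvex domains with H\"older boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<1$ we construct a bounded pseudoconvex domain with $C^\alpha$ boundary on which all bounded holomorphic functions extend across the boundary. Its hyperconvexity index is zero. The range of $\alpha$ is sharp: if the boundary of a bounded pseudoconvex domain is locally the graph of a function that is H\"older of every order less than one, then $\dbar$ can be solved smoothly up to the boundary, and some holomorphic function smooth on the closure cannot be continued.
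\end{abstract}

\maketitle

\section{Introduction}

A domain $\Omega\subset\C^n$ is called an $H^\infty$-domain of holomorphy if there are no nonempty open sets $W$ and $W'\subset W\cap\Omega$, with $W$ connected and not contained in $\Omega$, such that $f|_{W'}$ extends holomorphically to $W$ for every bounded holomorphic $f$ on $\Omega$. We say that $\Omega$ has $C^\alpha$ boundary if near each boundary point, in suitable complex affine coordinates,
$$
\Omega=\{\im z_n<g(z',\re z_n)\},\qquad g\in C^\alpha .
$$
We speak of a $C^{1-}$ boundary if $g$ can be taken in $\bigcap_{\alpha<1}C^\alpha$. This includes $C^1$, Lipschitz and log-Lipschitz boundaries. We write $C^\infty(\overline\Omega)$ for the restrictions of smooth functions on $\C^n$, $A^\infty(\Omega)$ for those that are holomorphic in $\Omega$, and $\delta$ for the boundary distance.

\medskip

How regular must the boundary of a bounded pseudoconvex domain be for bounded functions to detect it? For plurisubharmonic (psh) functions this is the hyperconvexity problem. After the work of Diederich--Forn\ae ss \cite{DF}, Kerzman--Rosay \cite{KR}, Demailly \cite{Dem} and Chen \cite{Chen}, the note of Wang--Yang \cite{WY} shows that a continuous boundary is enough (see also Harz \cite{Harz}).

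For holomorphic functions it is the Levi problem for $H^\infty$. Sibony \cite{Sib} found a counterexample that is the interior of its closure, but its boundary is not locally a graph. For $C^\infty$ boundaries the answer is positive, by Catlin \cite{Cat} and Hakim--Sibony \cite{HS}. Both rely on Kohn's theorem \cite{Kohn,Kohn2} that $\dbar$ is solvable in $C^\infty(\overline\Omega)$. Such solvability was also obtained by Dufresnoy \cite{Duf} for compact sets with a good Stein neighborhood basis, and by Michel--Shaw \cite{MS} for piecewise smooth domains. We show that, in contrast with hyperconvexity, no H\"older condition suffices.

\begin{theorem}\label{th:no}
Let $0<\alpha<1$ and $\tau>0$. There are $n$ and a bounded pseudoconvex domain $\Omega\subset\C^n$ with $C^\alpha$ boundary such that
\begin{enumerate}[(i)]
\item $\Omega$ is not an $H^\infty$-domain of holomorphy;
\item every negative psh function $\rho$ on $\Omega$ satisfies
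$$
\limsup_{z\to\partial\Omega}\ (-\rho(z))\,|\log\delta(z)|^{\tau}=\infty .
$$
\end{enumerate}
\end{theorem}

The second theorem shows that this is the exact threshold in the H\"older scale. No Stein neighborhood basis is assumed.

\begin{theorem}\label{th:yes}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $C^{1-}$ boundary. Then
\begin{enumerate}[(i)]
\item every $\dbar$-closed $(0,q)$-form, $q\ge1$, with coefficients in $C^\infty(\overline\Omega)$ equals $\dbar u$ for a form $u$ with coefficients in $C^\infty(\overline\Omega)$;
\item if $g_1,\dots,g_m\in A^\infty(\Omega)$ have no common zero in $\overline\Omega$, then $\sum f_jg_j=1$ for some $f_j\in A^\infty(\Omega)$;
\item $\Omega$ is the domain of existence of a function in $A^\infty(\Omega)$.
\end{enumerate}
\end{theorem}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) hold for all bounded domains with continuous boundaries, so all three statements fail for the domain in Theorem \ref{th:no}. On the other hand, for that domain and a small ball $B$, the set $\overline\Omega\cap\overline B$ has a Stein neighborhood basis, obtained by translating $\Omega$. Thus being an $H^\infty$-domain of holomorphy is not a local property of the boundary.

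The hyperconvexity index \cite{Chen17} is the supremum of the $\beta\ge0$ for which some negative psh exhaustion satisfies $-\rho\le C\delta^\beta$. It is positive for Lipschitz boundaries by Harrington \cite{Har}. The Green function estimate of \cite{WY} gives such a bound \emph{locally} for H\"older boundaries, and the acknowledgements of \cite{WY} report that the index is then positive. Theorem \ref{th:no}(ii) shows that this is not true globally; the theorem and the local estimate of \cite{WY} are unaffected. It also shows that the global bound $-\rho\le C|\log\delta|^{-\tau}$ expected in \cite[Section 3]{Chen} cannot hold with $\tau$ depending only on $\alpha$.

The dimension in Theorem \ref{th:no} depends on $\alpha$ and $\tau$. We do not know whether it can be kept fixed, or whether there is an example in $\C^2$.

\medskip

\noindent
\textbf{Sources of the ideas.} Section \ref{sec:horn} uses the worm of Diederich--Forn\ae ss \cite{DFworm}, and Sibony's idea \cite{Sib} that many thin needles force bounded functions to extend. The new point is a way to place these objects inside a domain with H\"older boundary. Section \ref{sec:newton} follows Dufresnoy \cite{Duf} in applying H\"ormander's estimate on shrinking neighborhoods. It uses Kohn's weights $e^{-\lambda|z|^2}$ and an iteration of Nash--Moser type to pass from local neighborhoods to a global solution.

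\section{A horn construction}\label{sec:horn}

Our domain lies over a base $B\subset\C^5$, and its fibres are thin horns. Over the $j$-th chart of the base the horn opens in the direction of $\re w_j$, which makes the boundary a graph. In passing from one chart to the next, a small length is replaced by a power of itself with exponent close to $1$. A H\"older boundary allows this, and around an annulus these exponents multiply to a large number. As a result, the domain contains analytic half-strips along which $\delta$ decays doubly exponentially. Along them there is room for so many needles that certain contour integrals of bounded holomorphic functions must vanish.

We write $\Lv$ for the Levi form. A $C^{1,1}$ function is psh if its Levi form is nonnegative almost everywhere. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$.

\subsection{The base} All constants in this subsection are absolute. The base variable is $x=(z,a,y)$, where $z=(z_1,z_2)$, $a\in\C$, $y\in\C^2$ and
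$$
z_1=e^{i\sigma},\quad \sigma=\xi+i\eta,\qquad z_2=e^{i\varsigma},\quad \varsigma=\vartheta+it .
$$
Derivatives are taken in the local coordinates $(\sigma,\varsigma,a,y)$, and $X$ denotes a tangent vector in these coordinates. For a small $\eta_0>0$ put
$$
B:=\{|\eta|<\eta_0,\ |t|<10,\ |a|<1,\ |y|<1\}.
$$
We need three functions $R$, $h$, $\psi$ near $\overline B$. The first is built from the following needles.

\begin{lemma}\label{lem:needles}
There are $C$, $N_0$ and smooth functions $v_N(z_2)$ on $\{|t|\le11\}$, $N\ge N_0$, such that $-3\le v_N\le1/4$, $v_N\le-2$ where $z_2^N=1$, $v_N\ge0$ where $t=1$, and
$$
|\nabla v_N|\le e^{CN},\qquad \Delta(e^\vartheta v_N)\ge C^{-1}e^\vartheta(1+|\nabla v_N|^2).
$$
\end{lemma}

\begin{proof}
Choose a smooth convex $\phi$ with $0\le\phi\le1/16$ on $[-11,11]$ and $\phi''\ge5$ on some interval $|t|\le t_0<1$. For a large constant $D$ put
$$
g:=\frac1{2DN}\log\left(|z_2^N-1|^2+e^{-2DN}\right),\qquad v_N:=\frac18+\phi(t)+4(e^g-1).
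$$
Then $g$ is subharmonic, $-1\le g\le12/D$, $|\nabla g|\le e^{(D+11)N}$, and $g=-1$ where $z_2^N=1$. On $t_0\le|t|\le11$ it tends to $\max(-t,0)/D$ in $C^2$ as $N\to\infty$. This gives the bounds on $v_N$ and $\nabla v_N$. Moreover
$$
e^{-\vartheta}\Delta(e^\vartheta v_N)=\frac18+\phi+\phi''-4+4e^g\left(\Delta g+|\nabla(\vartheta+g)|^2\right).
$$
This is at least $1+|\nabla(\vartheta+g)|^2$ for $|t|\le t_0$. For $|t|\ge t_0$ and large $N$ it is at least $1/8-O(1/D)$, and there $\nabla v_N$ is bounded.
\end{proof}

Let $\theta_k(\xi)=\theta_0(\xi-k)\ge0$, $k\in\mathbb Z$, be a smooth partition of unity, with $\theta_k$ supported in $[k-1,k+1]$ and equal to $1$ on $I_k:=[k-\frac14,k+\frac14]$. For any integers $N_k\ge N_0$ put $v:=\sum\theta_k(\xi)v_{N_k}(z_2)$. Since $|\theta_k'|^2\le C\theta_k$, Lemma \ref{lem:needles} and the Cauchy--Schwarz inequality give
$$
\Lv(e^\vartheta v)\ge e^\vartheta\left(C_1^{-1}|d\varsigma|^2-C_1|d\sigma|^2\right),
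$$
with $C_1$ independent of the $N_k$. Define
$$
R:=\re(ae^{it})+v+8C_1\eta^2+\tfrac1{100}(|a|^2+|y|^2).
$$
This function depends on the branch of $\xi$. Note that $e^\vartheta\re(ae^{it})=\re(ae^\varsigma)$ is pluriharmonic, that $e^\vartheta=|e^{\varsigma/2}|^2$, and that $\Lv(e^\vartheta\eta^2)\ge e^\vartheta(\frac14|d\sigma|^2-\eta^2|d\varsigma|^2)$. So if $\eta_0$ is small, independently of the $N_k$, we have near $\overline B$
\begin{equation}\label{eq:R}
\Lv(e^\vartheta R)\ge C^{-1}e^\vartheta|X|^2,\qquad R<\re(ae^{it})+\tfrac13,\qquad R<0\ \text{ if }\xi\in I_k,\ z_2^{N_k}=1 .
\end{equation}

Next put $h:=1-3\eta^2-c_0(t^2+|a|^2+|y|^2)$. For small $\eta_0$ and $c_0>0$ we have $1/2\le h\le1$, and both $-h$ and $-e^{-2\xi}h$ are strictly psh near $\overline B$.

Finally let $y^i:=(2^{-i},0)$ for $i\ge2$, and $E:=\{0,y^2,y^3,\dots\}\subset\R^2$. Let $d$ be a regularized distance to $E$ in $\R^2$ (see \cite[Chapter VI]{Stein}). Thus $d$ is comparable to the distance, and off $E$ it is smooth with $|\nabla d|+d|\nabla^2d|\le C$. Using a cutoff at scale $2^{-i}$ we arrange that $d=|\cdot-y^i|$ near $y^i$. We write $d=d(\re y)$ and put
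$$
p:=1-\cos(\xi+\log d),\qquad \psi:=4e^{2\pi}\left(d^2p+C_2d^2\eta^2+C_3|\im y|^2\right),
$$
with $p:=2$ where $d=0$. Then $\psi$ is $C^{1,1}$. We have $\Lv(d^2p)\ge-C(d^2|d\sigma|^2+|dy|^2)$ and $\Lv(d^2\eta^2)\ge\frac14d^2|d\sigma|^2-C|dy|^2$. Hence $\psi$ is psh if $C_2$ and then $C_3$ are large. \emph{On the set $\{p<2\}$ we always use the branch of $\xi$ with $|\xi+\log d|<\pi$.} Put
$$
\mathcal P:=\{(z_1,y):|\eta|<\eta_0,\ |y|<1,\ p<1,\ e^{2\xi}\psi<1/4\}.
$$
This open set contains the surface $\Gamma:=\{y\in\R^2\setminus E,\ |y|<1,\ z_1=e^{-i\log d}\}$. There is $\eta_1>0$, independent of $i$, such that it also contains the half-strips
\begin{equation}\label{eq:strip}
\sigma\mapsto(e^{i\sigma},\,y^i+e^{-\sigma}u),\qquad \xi>\xi_i,\ \ |\eta|<\eta_1,
\end{equation}
for all $u\in\C^2$ with $|u-(0,1)|<\eta_1$, provided $\xi_i$ is large. Indeed, on them $d=e^{-\xi}(1+O(\eta_1))$ and $\im y=O(\eta_1e^{-\xi})$.

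Let $e^{-\kappa_0}$ be the minimum on $I_{-1}\cup I_1$ of the harmonic measure of $I_0$ in $\{|\xi|<2,\ |\eta|<\eta_1\}$. If $\rho\not\equiv-\infty$ is negative and subharmonic on one of the half-strips, then consecutive numbers $\min_{I_k}(-\rho)$ differ by a factor of at most $e^{\kappa_0}$. Hence for large $k$
\begin{equation}\label{eq:harnack}
C_\rho^{-1}e^{-\kappa_0k}\le\min_{I_k}(-\rho)\le C_\rho e^{\kappa_0k}.
\end{equation}

\subsection{The horn} Fix $\kappa>\max(2,\kappa_0,\kappa_0/\tau)$ and $0<\varepsilon\le1/8$ with $\alpha(1+4\varepsilon)\le1$. In the definition of $R$ take
$$
N_k:=N_0+\lceil e^{\kappa k}\rceil .
$$

For each $z^0$ in $Z:=\{|\eta|\le\eta_0,\ |t|\le10\}$ there is a smooth function $b(z_1)$ near $Z$ such that $|b-1|\le\varepsilon$, and $e^{\kappa\xi}b$ is subharmonic everywhere and constant near $z^0$. To see this, take a small disc about $z_1^0$ on which $\kappa|\xi-\xi^0|\le\varepsilon/8$. Choose $m>0$ so small that $m\big|\log|z_1-z_1^0|\big|\le\varepsilon/8$ outside the disc. Let $\log b$ be $m\log|z_1-z_1^0|$ outside the disc, and a regularized maximum of this function and $-\varepsilon/2-\kappa(\xi-\xi^0)$ inside it.

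We can therefore cover $Z$ by open balls $U_j=B(z^j,r_j)$, $1\le j\le J$, with functions $b_j(z_1)$ such that
\begin{equation}\label{eq:b}
|b_j-1|\le\varepsilon,\qquad e^{\kappa\xi}b_j\ \text{is subharmonic},\qquad e^{\kappa\xi}b_j\ \text{is constant on }4U_j .
\end{equation}
The balls are so small that $\vartheta-\vartheta_j$, where $\vartheta_j:=\vartheta(z^j)$, is well defined on $4U_j$ and of modulus at most $1$. Let $0\le\chi_j(z)\le1$ be smooth, equal to $1$ on $2U_j$ and supported in $3U_j$. For $\zeta\in\C$ and a large constant $M$ put
$$
q_j(z,\zeta):=\frac{7+e^{\gamma_j}}8\,|\zeta|^2-\chi_j\,|\zeta|\re\zeta,\qquad \gamma_j:=M\left(|z-z^j|^2-r_j^2\right)_+^3 .
$$
This function is $C^{1,1}$ and positively homogeneous of degree $2$ in $\zeta$. From now on $C$ may depend on all choices made so far.

\begin{lemma}\label{lem:q}
For large $M$ the following hold.
\begin{enumerate}[(a)]
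\item $q_j\ge|\zeta|(|\zeta|-\re\zeta)$ on $2U_j$, and $q_j\ge|\zeta|^2$ if $z\notin2U_j$ or $\re\zeta\le0$.
\item $\partial q_j/\partial\re\zeta\le0$ if $z\in U_j$.
\item For $\zeta\ne0$ we have $\Lv q_j\ge\frac1{16}|d\zeta|^2$ and $|\partial q_j|^2\le Cq_j\Lv q_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds once $e^{\gamma_j}\ge9$ off $2U_j$. The derivative in (b) is $-(|\zeta|-\re\zeta)^2/|\zeta|$. For (c) we use
$$
\Lv(e^{\gamma_j}|\zeta|^2)\ge|\zeta|^2\Lv\gamma_j,\qquad \Lv(|\zeta|\re\zeta)\le\tfrac34|d\zeta|^2 .
$$
The derivatives of $\chi_j$ vanish on $2U_j$, and off $2U_j$ the form $\Lv\gamma_j$ is as large as we please. Hence
$$
\Lv q_j\ge\tfrac1{16}\left(|d\zeta|^2+|\zeta|^2\Lv\gamma_j\right).
$$
Since $q_j\ge0$ has bounded second derivatives in $\zeta$, we have $|\partial_\zeta q_j|^2\le Cq_j|d\zeta|^2$. Also $|\partial_zq_j|^2\le Cq_j|\zeta|^2\Lv\gamma_j$. Off $2U_j$ this follows from (a). On $2U_j$ it follows from $q_j\ge\gamma_j|\zeta|^2/8$ and $|\partial\gamma_j|^2\le2\gamma_j\Lv\gamma_j$.
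\end{proof}

Three parameters remain, and they are chosen in this order: a small $\mu>0$, a small $r>0$ and a large $s$. The constants $C$ do not depend on them. Put
$$
c:=\mu^3,\qquad \Theta(m):=(e^m-1)_+^3,\qquad \Lambda_*:=se^{\kappa\xi}\ \text{ on }\{p<2\}.
$$
Note that $\Lambda_*$ is comparable to $sd^{-\kappa}$. For $w\in\C^J$ we define $\Lambda=\Lambda(x,w)\in\R$ by the equation
\begin{equation}\label{eq:Lambda}
\sum_j\chi_j\left(|\omega_j|^2+2\re\omega_j\right)+T=6J,\qquad \omega_j:=e^{\Lambda b_j}w_j,\quad T:=\chi(p)\,\Theta\Big(\frac{\Lambda-\Lambda_*}\mu\Big),
\end{equation}
where $T=0$ if $p=2$. One should think of $e^{-\Lambda}$ as the size of $w$, cut off from below at $e^{-\Lambda_*}$.

The left side of \eqref{eq:Lambda} is $C^2$ in $(x,w,\Lambda)$. We have $T_\Lambda\ge T$ and $b_j(2|\omega|^2+2\re\omega)\ge\frac12(|\omega|^2+2\re\omega)-2$. So at any solution
\begin{equation}\label{eq:denominator}
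\partial_\Lambda\big(\text{left side of \eqref{eq:Lambda}}\big)\ge1+T_\Lambda/2 .
\end{equation}
Thus there is at most one solution. It exists on an open set and is $C^2$ there; elsewhere we put $\Lambda=\infty$. If $r$ is small and $s$ is large, then \emph{$\Lambda$ is as large as we please on $\{|w|\le2r\}$}. Define $Q:=\sum_jq_j(z,\omega_j)$ and
\begin{align*}
G_0&:=\log\Lambda+Q-h, & G_1&:=Q-c^2h,\\
G_2&:=(\Lambda/s)^{2/\kappa}\psi+Q-h, & G_3&:=|w|^2-r^2h .
\end{align*}
On the open set $\mathcal T:=\{p<2,\ \Lambda_*-1<\Lambda<\infty\}$ define also
$$
G_4:=R+\frac Qc-10\sum_j\chi_j\,e^{\vartheta_j-\vartheta}e^{\Lambda_*b_j}\re w_j .
$$
Put
\begin{align*}
\mathcal S&:=\{(x,w): x\in\overline B,\ |w|\le r,\ \Lambda<\infty,\ G_1\le0,\ G_2\le0\},\\
\Omega_0&:=\{(x,w)\in\mathcal S: x\in B,\ G_1,G_2,G_3<0,\ \text{and }G_4<0\text{ if }(x,w)\in\mathcal T\}.
\end{align*}

\begin{lemma}\label{lem:S}
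The following hold on $\mathcal S$.
\begin{enumerate}[(a)]
\item $|\omega_j|\le C$ and $\re\omega_j\ge-c$ for all $j$, and $|\omega_j|\le c$ if $z\notin2U_j$.
\item If $p<2$ and $\Lambda\ge\Lambda_*-2$, then $p\le1/2$ and $\Lambda\le\Lambda_*+C\mu$.
\item $G_4<0$ at the points of $\mathcal T$ where $\Lambda\le\Lambda_*$.
\end{enumerate}
Moreover $\Omega_0$ is open, and the part of $\mathcal S$ where $y$ lies in a compact subset of $\C^2\setminus E$ is compact.
\end{lemma}

\begin{proof}
Part (a) follows from $Q\le c^2$, Lemma \ref{lem:q}(a) and \eqref{eq:Lambda}, in which every summand is at least $-1$. In (b), $G_2\le0$ gives
$$
4e^{2\pi}d^2p\le\psi\le(s/\Lambda)^{2/\kappa}\le2e^{-2\xi}\le2e^{2\pi}d^2 .
$$
So $p\le1/2$ and $\chi(p)=1$, and then $T\le7J$ bounds $\Lambda$.

In (c) we have $T=0$, so $|\omega_j|\ge3/2$ for some $j$. By Lemma \ref{lem:q}(a), $z\in2U_j$ and $\re\omega_j\ge1$. The $j$-th term of the sum in $G_4$ is thus at least $1/e$, and the others are at least $-Cc$. Since $R\le2<10/e$, we get $G_4<0$.

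By (b), $\Lambda=\Lambda_*-1$ on the relative boundary of $\mathcal S\cap\mathcal T$ in $\mathcal S$. By (c), the condition on $G_4$ is void near such points, so $\Omega_0$ is open. Finally, if $y$ stays away from $E$, then $|\im y|$ or $d$ is bounded below. In either case $\Lambda$ is bounded, by $G_2\le0$ or by (b). This gives the compactness.
\end{proof}

\begin{lemma}\label{lem:psh}
The $C^{1,1}$ functions $G_0$, $G_1$, $\Lambda^{-2/\kappa}G_2$ and $G_3$ are strictly psh near $\mathcal S$. Each local branch of $e^\vartheta G_4$ is strictly psh near $\mathcal S\cap\mathcal T$.
\end{lemma}

\begin{proof}
This is clear for $G_3$. We estimate the other Levi forms at a point $P^0$ close to $\mathcal S$ where no $w_j$ vanishes. Values at $P^0$ carry the superscript $0$. Write
$$
\Lambda=(\Lambda^0+\ell)e^{\kappa(\xi-\xi^0)},\qquad \beta_j:=e^{\kappa(\xi-\xi^0)}b_j ,
$$
so that $\ell(P^0)=0$ and $\Lambda b_j=(\Lambda^0+\ell)\beta_j$. Let $H_j(\sigma)$ be the complex affine function, real at $\sigma^0$, whose real part agrees with $\beta_j$ to first order there. We use the holomorphic coordinates $x$ and $\hat w_j:=e^{\Lambda^0H_j}w_j$, and write $(X,W)$ for a tangent vector. If $z^0\in4U_j$, then $H_j=\beta_j$ is a real constant near $z^0$. Otherwise $\chi_j=0$ near $z^0$, and $q_j$ depends on $\zeta$ only through $|\zeta|$.

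\smallskip
\emph{Step 1: the function $\ell$.} Equation \eqref{eq:Lambda} reads $F+T=6J$, where
$$
F=\sum_{j:\,z^0\in4U_j}\chi_j(z)\left(e^{2\beta_j\ell}|\hat w_j|^2+2e^{\beta_j\ell}\re\hat w_j\right).
$$
By Lemma \ref{lem:S}(a), the derivatives of $F$ of order at most two are bounded, and $F_z$, $F_{zz}$, $F_{z\ell}$ are $O(c)$. By Lemma \ref{lem:S}(b), near $P^0$ either $T\equiv0$, or
$$
T=\Theta\left(\mu^{-1}(\Lambda^0-\Lambda_*^0+\ell)e^{\kappa(\xi-\xi^0)}\right)
$$
and the argument of $\Theta$ is at most $C$. In the second case we have at $P^0$
$$
T_\ell=\Theta'/\mu,\qquad|T_\xi|\le C\Theta',\qquad|T_{\xi\xi}|+\mu|T_{\xi\ell}|+\mu^2|T_{\ell\ell}|\le C\sqrt{\Theta'} .
$$
In the first case read $\Theta'=0$. Implicit differentiation and \eqref{eq:denominator} give $|\ell_{\hat w}|\le C$, $|\ell_z|\le C\mu$ and
$$
|\ell_{zz}|\le C\,\frac{\mu^2+\sqrt{\Theta'}}{1+\Theta'/(2\mu)}\le C\sqrt\mu .
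$$
The remaining second derivatives are $O(\mu^{-2})$, and $\ell$ does not depend on $a$ or $y$. Hence
\begin{equation}\label{eq:ell}
|\partial\ell|\le C(|W|+\mu|X|),\qquad|\Lv\ell|\le C\left(\mu^{-5}|W|^2+\sqrt\mu\,|X|^2\right).
\end{equation}

\emph{Step 2: the function $Q$.} Let $g$ be one of the pluriharmonic functions $0$, $-2(\xi-\xi^0)$, $\vartheta-\vartheta^0$. By homogeneity,
$$
e^gQ=\sum_jq_j(z,\hat w_j)e^{E_j},\qquad E_j:=g+2\Lambda^0(\beta_j-\re H_j)+2\beta_j\ell .
$$
The term of $E_j$ containing the large number $\Lambda^0$ vanishes to second order at $P^0$, and it is psh by \eqref{eq:b}. So at $P^0$ we have $E_j=0$ and
$$
|\partial E_j|\le|\partial g|+C(|W|+\mu|X|),\qquad \Lv E_j\ge-C\left(\mu^{-5}|W|^2+\sqrt\mu\,|X|^2\right).
$$
Lemma \ref{lem:q}(c) gives $\Lv(q_je^{E_j})\ge\frac12\Lv q_j-Cq_j|\partial E_j|^2+q_j\Lv E_j$. Since $Q\le2c^2=2\mu^6$, for small $\mu$ we obtain
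\begin{equation}\label{eq:Q}
\Lv(e^gQ)\ge\tfrac1{64}|W|^2-Cc^2\left(\sqrt\mu\,|X|^2+|\partial g|^2\right).
\end{equation}

\emph{Step 3: conclusion.} For $G_1$ take $g=0$ in \eqref{eq:Q}; the error is absorbed by $c^2\Lv(-h)$.

Next, \eqref{eq:Q} shows that the Levi forms of $Q-h$ and $e^{-2(\xi-\xi^0)}(Q-h)$ are at least $(|X|^2+|W|^2)/C$. These two functions have bounded values and first derivatives at $P^0$. Now
\begin{align*}
G_0&=\kappa(\xi-\xi^0)+\log(\Lambda^0+\ell)+(Q-h),\\
(s/\Lambda)^{2/\kappa}G_2&=\psi+(s/\Lambda^0)^{2/\kappa}\,(1+\ell/\Lambda^0)^{-2/\kappa}\,e^{-2(\xi-\xi^0)}(Q-h).
\end{align*}
By \eqref{eq:ell}, the terms with $\ell$ cause relative errors $O(\mu^{-5}/\Lambda^0)$. These are negligible because $\Lambda^0$ is large.

Finally, $\Lambda_*b_j$ is locally constant over $4U_j$. Hence
$$
e^{\vartheta-\vartheta^0}G_4=e^{\vartheta-\vartheta^0}(R+Q/c)-\sum_jA_j\chi_j\re\hat w_j
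$$
with constants $A_j$, which are bounded since $|\Lambda^0-\Lambda_*^0|\le2$. By \eqref{eq:R}, \eqref{eq:Q} and Lemma \ref{lem:S}(a), the Levi form of this function is at least
$$
C^{-1}|X|^2+\frac{|W|^2}{64c}-Cc|X|^2-C|X||W| ,
$$
which is positive definite for small $c$.
\end{proof}

\begin{lemma}\label{lem:cusp}
For every $P^*=(x^*,w^*)\in\partial\Omega_0$ there is a vector $\mathbf v$, whose $y$-component is zero unless $|y^*|=1$, such that
\begin{equation}\label{eq:cusp}
B(P+2\lambda\mathbf v,\lambda^{1+4\varepsilon})\subset\Omega_0
\end{equation}
for all $P\in\Omega_0$ near $P^*$ and all $\lambda$ in some interval $(0,\lambda_0)$.
\end{lemma}

\begin{proof}
Choose $j$ with $z^*\in U_j$, let $e_j$ be the $j$-th basis vector of $\C^J$, and put $D:=\partial/\partial\re w_j$. Let $\mathbf n\in\C^5$, $|\mathbf n|\le1$, point strictly inward in each factor of $B$ whose boundary contains the corresponding coordinate of $x^*$, and let it vanish in the other factors. Constants $C'$ may depend on $\mu$, but not on $r$ or $s$.

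On the part of $\mathcal S$ over $U_j$, equation \eqref{eq:Lambda} and Lemmas \ref{lem:q}(b) and \ref{lem:S} give
$$
D\Lambda\le-e^{(1-\varepsilon)\Lambda}/C',\qquad DQ\le Q\,D\Lambda .
$$
Let $G$ be $\Lambda$, or any of $G_1,G_2,G_4$ that vanishes at the point considered. Then
\begin{equation}\label{eq:gradients}
DG\le-\frac{e^{(1-\varepsilon)\Lambda}}{C'\Lambda},\qquad|\nabla_wG|\le C'e^{(1+\varepsilon)\Lambda},\qquad|\nabla_xG|\le C'e^{\Lambda/2}.
\end{equation}
For the first two bounds, use $Q\ge c^2/2$ if $G_1=0$, use $1/4\le(\Lambda/s)^{2/\kappa}\psi\le1$ if $G_2=0$, and use $|\Lambda-\Lambda_*|\le1$ for $G_4$. For the third, all $x$-derivatives are $O(\Lambda)$ except those of $R$. By Lemma \ref{lem:needles}, on $\mathcal T$ we have $|\nabla R|\le\exp(Ce^{\kappa\xi})=\exp(C\Lambda_*/s)\le e^{\Lambda/2}$.

Suppose first that $G_3(P^*)<0$, and put $\mathbf v:=(\mathbf n,e_j)$. Since $\Lambda$ is large, \eqref{eq:gradients} shows that each such $G$ has negative derivative in every direction $\mathbf v'$ with
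\begin{equation}\label{eq:cone}
|\mathbf v'-\mathbf v|\le e^{-3\varepsilon\Lambda}.
\end{equation}
Consider a short segment that starts at a point of $\Omega_0$ near $P^*$, in a direction $\mathbf v'$ that is close to $\mathbf v$ and satisfies \eqref{eq:cone} at the starting point. Along it $x\in B$ and $G_3<0$. While it stays in $\Omega_0$ the function $\Lambda$ decreases, so \eqref{eq:cone} persists. At a first exit point, one of $G_1,G_2,G_4$ would vanish with nonnegative derivative. So the segment stays in $\Omega_0$.

In particular $P':=P+\lambda\mathbf v\in\Omega_0$ and $\Lambda(P')\le\Lambda(P)$. Lemma \ref{lem:S}(a) at $P$ and $P'$ gives $\lambda\le Ce^{-(1-\varepsilon)\Lambda(P')}$. Hence $e^{-3\varepsilon\Lambda(P')}\ge\lambda^{4\varepsilon}$ for small $\lambda$. It follows that $P'+\lambda\mathbf v'\in\Omega_0$ whenever $|\mathbf v'-\mathbf v|\le\lambda^{4\varepsilon}$, which is \eqref{eq:cusp}.

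Suppose now that $G_3(P^*)=0$. Then $|w^*|\ge r/2$, so $\Lambda\le2\log(C/r)$ on $\Omega_0$ near $P^*$. As $s$ is chosen after $r$, we have $P^*\in\mathcal S\setminus\overline{\mathcal T}$ and $G_2(P^*)<0$. In the direction $\mathbf u:=(0,-b_1w_1^*,\dots,-b_Jw_J^*)$, the derivative of every $\omega_i$ at $P^*$ is zero. So the derivative of $G_1$ is zero, while that of $G_3$ is negative. Take $\mathbf v:=(\mathbf n,M_1e_j)+M_2\mathbf u$ with $1\ll M_1\ll M_2$. Then each of the $C^1$ functions defining $\Omega_0$ that vanishes at $P^*$ has negative derivative in the direction $\mathbf v$. This gives a cone condition, which implies \eqref{eq:cusp}.
\end{proof}

\subsection{The domain} In $\Omega_0$ all the half-strips lie in the slice $w=0$. We now move them into different slices.

\begin{proof}[Proof of Theorem \ref{th:no}]
Choose nonzero vectors $w^i\in\C^J$, $i\ge2$, whose directions are dense in the unit sphere and whose lengths are sufficiently small and tend to zero sufficiently fast. Put
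$$
\varphi(y):=\sum_i\chi\left(2^{i+3}|y-y^i|\right)w^i,\qquad \Psi(x,w):=(x,w+\varphi(y)),\qquad\Omega_1:=\Psi(\Omega_0).
$$
The summands of $\varphi$ have disjoint supports. We take $\xi_i$ so large that $\varphi=w^i$ on the half-strips \eqref{eq:strip}. The domain $\Omega$ will be a component of $\Omega_1\subset\C^{5+J}$.

\smallskip
\emph{Pseudoconvexity.} We claim that the functions of Lemma \ref{lem:psh}, composed with $\Psi^{-1}$, remain psh near $\Psi(\mathcal S)$. For $e^\vartheta G_4$ we claim and need this only over the closed subset $\{p<2,\ \Lambda\ge\Lambda_*\}$ of $\mathcal S$. Over the shell $1\le2^{i+3}|y-y^i|\le3/2$ the set $\mathcal S$ is compact, so the claim holds there if $|w^i|$ is small. It holds over $y=0$, because $\varphi$ is $C^2$ with vanishing $2$-jet at $0$. Elsewhere $\Psi$ is locally a translation.

The bounded open set $\Psi(\Omega_0\cap\{G_0<k\})$ has its closure in $\Psi(\mathcal S)$. Near each of its boundary points it is therefore defined by psh inequalities, so it is pseudoconvex. Letting $k\to\infty$, we see that $\Omega_1$ is pseudoconvex.

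\smallskip
\emph{The boundary.} The map $\Psi$ is bi-Lipschitz, and near $P^*$ it commutes with translation along the vector $\mathbf v$ of Lemma \ref{lem:cusp}. So \eqref{eq:cusp} holds for $\Omega_1$ near $\Psi(P^*)$, with the radius divided by a constant. It then holds for $P\in\overline\Omega_1$ as well. For small $\lambda>0$ it follows that $\Psi(P^*)+\lambda\mathbf v\in\Omega_1$ and $\Psi(P^*)-\lambda\mathbf v\notin\overline\Omega_1$. Take $-\mathbf v$ as the direction of $\im z_n$. Then $\Omega_1$ is locally the region below the graph of a function $g$, and \eqref{eq:cusp} says that $g$ is H\"older of order $1/(1+4\varepsilon)\ge\alpha$.

\smallskip
\emph{Proof of (i).} Let $x\in B$ with $(z_1,y)\in\mathcal P$. At $(x,0)$ we have $Q=0$ and $\Lambda_*\le\Lambda\le\Lambda_*+1$. Thus $G_1,G_2,G_3<0$ there, and
\begin{equation}\label{eq:slice}
(x,\varphi(y))\in\Omega_1\iff R(x)<0 .
\end{equation}
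Let $f$ be holomorphic on $\Omega_1$ with $|f|\le1$, let $\nu\in\mathbb Z$, and let $A$ be a small disc about $9/10$. Put
$$
\mathcal M(z_1,y,a,w):=\frac1{2\pi i}\left(\int_{t=\pi}-\int_{t=-\pi}\right)f\,z_2^{-\nu-1}\,dz_2 .
$$
This function is bounded and holomorphic on the open set where both circles lie in $\Omega_1$. By \eqref{eq:R} and \eqref{eq:slice}, that set contains all points with $(z_1,y)\in\mathcal P$, $a\in\overline A$ and $w=\varphi(y)$.

Fix $(z_1,y)$ on a half-strip \eqref{eq:strip} with $\sigma\in I_k$, and put $w=w^i$ and $N=N_k$. We claim that
\begin{equation}\label{eq:small}
|\mathcal M(z_1,y,a,w^i)|\le C_\nu e^{-N_k/C},\qquad a\in A .
\end{equation}
Write $a(\lambda):=-e^{-i\lambda}$ for $\lambda$ in $\Pi:=\{|\re\lambda|<4,\ -1/4<\im\lambda<0\}$. By \eqref{eq:R}, we have $R<0$ at $(z_2,a(\lambda))$ if $|t-\re\lambda|\le1$, and also if $z_2^N=1$. Let $f_\nu(\lambda)$ be the $\nu$-th Laurent coefficient of $f(\cdot,a(\lambda))$ on the annulus $|t-\re\lambda|\le1$, and put
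$$
S(\lambda):=\frac1N\sum_{\zeta^N=1}f(\zeta,a(\lambda))\,\zeta^{-\nu}.
$$
Both functions are holomorphic on $\Pi$ and bounded independently of $N$. For $|\re\lambda|<1/2$ the annulus contains $\{|t|\le1/2\}$, so
$$
|S-f_\nu|=\Big|\sum_{m\ne0}f_{\nu+mN}\Big|\le C_\nu e^{-N/2}.
$$
By the two-constants theorem, $|S-f_\nu|\le C_\nu e^{-N/C}$ on any fixed compact subset of $\Pi$. Each $a\in A$ equals $a(\lambda)$ with $\re\lambda$ near $-\pi$, and then $\mathcal M=f_\nu(\lambda+2\pi)-f_\nu(\lambda)$. Since $S(\lambda+2\pi)=S(\lambda)$, this proves \eqref{eq:small}.

We have $N_k\ge e^{\kappa k}$ with $\kappa>\kappa_0$. So \eqref{eq:small} contradicts \eqref{eq:harnack} for $\log|\mathcal M|$ minus a constant, unless $\mathcal M(\cdot,\cdot,a,w^i)$ vanishes on the half-strip. As $u$ varies, the half-strips fill an open set $O_i$ in the $(z_1,y)$-space, and $\mathcal M=0$ on $O_i\times A\times\{w^i\}$.

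Let $o\in\Gamma$ be the point over $y=(0,1/2)$. Choose a ball $U$ about $o$ and $r'>0$ such that both circles lie in $\Omega_1$ over $U\times A\times\{|w|<r'\}$. Join $o$ to a point of $O_i$ by the compact path in $\Gamma$ on which $y$ moves horizontally to $(2^{-i},1/2)$ and then vertically towards $y^i$. This path meets the support of no summand of $\varphi$ except the $i$-th, so $|w^i-\varphi(y)|\le|w^i|$ on it. If $|w^i|$ is small, both circles at height $w=w^i$ therefore stay in $\Omega_1$ along the path. By analytic continuation, $\mathcal M=0$ on $U\times A\times\{w^i\}$ for all large $i$.

Since $w^i\to0$ with dense directions, the lowest homogeneous term of $\mathcal M$ in $w$ would vanish on a dense subset of the sphere. Thus $\mathcal M\equiv0$ on $U\times A\times\{|w|<r'\}$, for every $\nu$. So the Laurent series of $f$ on the two circles coincide, and they extend $f$ from both circles to the connected set
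$$
\{(z_1,y)\in U,\ a\in A,\ |w|<r',\ |t|\le\pi\}.
$$
This set is not contained in $\Omega_1$, by \eqref{eq:slice}, since $R>0$ when $a=9/10$ and $t=1$. Taking for $f$ the characteristic function of a component, we see that both circles lie in one component $\Omega$ of $\Omega_1$. A bounded holomorphic function on $\Omega$ extends by zero to $\Omega_1$, and (i) follows.

\smallskip
\emph{Proof of (ii).} Fix a large $i$. Take the half-strip \eqref{eq:strip} with $u=(0,1)$, and put $z_2=e^{-\pi}$, $a=9/10$, $w=w^i$. It lies in $\Omega$, by the path above. Let $P_k$ be its point $\sigma=k$. By \eqref{eq:harnack}, $-\rho(P_k)\ge e^{-\kappa_0k}/C_\rho$.

Suppose that a point $(x,-\lambda e_1)$ with $\lambda>0$ lies in $\Omega_0$. Then $-c\le\omega_1<0$, so $T>0$ by \eqref{eq:Lambda}. Hence $\Lambda>\Lambda_*$ and $\lambda\le e^{-\Lambda_*/2}$. This shows that $|\log\delta(P_k)|\ge se^{\kappa k}/2$. Since $\kappa\tau>\kappa_0$, (ii) follows.
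\end{proof}

\section{A Newton iteration proof}\label{sec:newton}

We use the following form of H\"ormander's estimate.

\begin{theorem}[see Lemma 4.4.1 in \cite{Hor}]\label{th:hormander}
Let $D\subset\C^n$ be a pseudoconvex open set and let $\varphi\in C^2(D)$ satisfy $\Lv\varphi\ge|dz|^2$. For every $\dbar$-closed $(0,q)$-form $f\in L^2(D,e^{-\varphi})$, $q\ge1$, there is $u$ with $\dbar u=f$ and
$$
\int_D|u|^2e^{-\varphi}\le2\int_D|f|^2e^{-\varphi}.
$$
\end{theorem}

Let $\Omega$ be as in Theorem \ref{th:yes}. We may assume that $K:=\overline\Omega\subset B(0,1/2)$. Let $K_\epsilon$ be the open $\epsilon$-neighborhood of $K$, and let $\|\cdot\|_\epsilon$ be the norm of $L^2(K_\epsilon)$. The hypothesis on $\Omega$ enters the proof of Theorem \ref{th:yes}(i) only through the next lemma.

\begin{lemma}\label{lem:local}
There is $r>0$ with the following property. If $\gamma>1$ and $\epsilon$ is small in terms of $\gamma$, then for every ball $B$ of radius $r$ there is a pseudoconvex open set $D$ with $K_{\epsilon^\gamma}\cap B\subset D\subset K_\epsilon$.
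\end{lemma}

\begin{proof}
Cover $\partial\Omega$ by finitely many graph charts. Choose $r$ so that each ball of radius $2r$ meeting $\partial\Omega$ lies in one of them. If $2B$ misses $\partial\Omega$, take $D=\Omega\cap B$. Otherwise take $D=B\cap(\Omega+\epsilon v/2)$, where $v$ is the upward unit vector of the chart. Fix $\alpha<1$ with $\alpha\gamma>1$. A point of $K_{\epsilon^\gamma}\cap B$ lies at height at most $C\epsilon^{\alpha\gamma}<\epsilon/2$ above the graph, so it belongs to $D$.
\end{proof}

The worm domain shows that these local neighborhoods cannot in general be glued. They still give global approximate solutions, at a cost that is only polynomial in the accuracy.

\begin{lemma}\label{lem:approx}
There is $C$ such that the following holds for all small $\epsilon$ and all $\Theta\ge e$. Put $\epsilon':=\epsilon^{5/4}$. If $f$ is a $(0,q)$-form, $q\ge1$, with $f,\dbar f\in L^2(K_\epsilon)$, then there is $u$ on $K_{\epsilon'}$ with
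$$
\|u\|_{\epsilon'}\le C\Theta\left(\|f\|_\epsilon+\|\dbar f\|_\epsilon\right),\qquad\|f-\dbar u\|_{\epsilon'}\le C\left(\Theta^{-1}\|f\|_\epsilon+\Theta\|\dbar f\|_\epsilon\right).
$$
\end{lemma}

\begin{proof}
Put $\lambda:=\log\Theta$ and $|f|_\epsilon:=\|e^{-\lambda|z|^2}f\|_\epsilon$. In real coordinates $x_1,\dots,x_{2n}$, a $k$-slab of width $\rho$ is a set $\{|x_i-a_i|\le\rho\text{ for }i>k\}$. We prove the following statement by induction on $k=0,\dots,2n$, for all $q\ge1$ at once.

\smallskip
$(P_k)$ \emph{There is $A_k\ge1$, and for each small $\rho$ there are $c,C>0$ independent of $\lambda$, $\gamma$ and $\epsilon$, with the following property. Let $\gamma>1$ and let $\epsilon$ be small in terms of $\gamma$. If $f$ is supported in a $k$-slab of width $\rho$, then there is $u$ on $K_{\epsilon^\gamma}$, supported in the concentric $k$-slab of width $A_k\rho$, with}
\begin{equation}\label{eq:Pk}
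|u|_{\epsilon^\gamma}\le C|f|_\epsilon,\qquad|f-\dbar u|_{\epsilon^\gamma}\le C\left(e^{-c\lambda}|f|_\epsilon+|\dbar f|_\epsilon\right).
\end{equation}

A $0$-slab is a cube $I$. For small $\rho$, the cube $3I$ lies in a ball of radius $r$; let $D$ be given by Lemma \ref{lem:local}. Choose a smooth $\phi\ge0$ with $\Lv\phi\le\frac12|dz|^2$ that vanishes on $I$ and equals a constant $c>0$ outside $2I$. We apply Theorem \ref{th:hormander} with $\varphi=2\lambda(|z|^2-\phi)$.

Let $g$ be the orthogonal projection of $f$ onto the $\dbar$-closed forms in $L^2(D,e^{-\varphi})$. Then $f-g$ is the minimal solution of $\dbar v=\dbar f$, so its norm in this space is at most $\sqrt2\,|\dbar f|_\epsilon$. Also $g=\dbar u_0$ with $u_0$ of norm at most $\sqrt2\,|f|_\epsilon$. Put $u:=\chi u_0$, where $\chi$ is a cutoff function equal to $1$ on $2I$ and supported in $3I$. Then
$$
f-\dbar u=\chi(f-g)-\dbar\chi\wedge u_0 ,
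$$
and $\phi=c$ on the support of $\dbar\chi$. This proves $(P_0)$.

Assume $(P_k)$, and let $f$ be supported in a $(k+1)$-slab of width $\rho$. Put $\theta_m:=\theta(x_{k+1}/\rho-m)$ for $m\in\mathbb Z$, where $\theta$ is smooth, $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The form $g_m:=\dbar\theta_m\wedge f$ is supported in a $k$-slab of width $\rho$, and $|\dbar g_m|_\epsilon\le C|\dbar f|_\epsilon$. Apply $(P_k)$ to $g_m$ with exponent $\sqrt\gamma$, and call the result $v_m$; take $v_m=0$ if $g_m=0$. Put
$$
f_m:=(\theta_m-\theta_{m+1})f-v_m+v_{m+1}.
$$
Only $O(1/\rho)$ of these forms are nonzero, and their sum is $f$. Each is supported in a $k$-slab of width $2A_k\rho$ with the same $a_i$ for $i>k+1$. Moreover
$$
\dbar f_m=(g_m-\dbar v_m)-(g_{m+1}-\dbar v_{m+1})+(\theta_m-\theta_{m+1})\dbar f .
$$
So on the smaller neighborhood, $f_m$ and $\dbar f_m$ are bounded by the two right sides in \eqref{eq:Pk}. Apply $(P_k)$ to each $f_m$, again with exponent $\sqrt\gamma$, and add the results. This proves $(P_{k+1})$.

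In $(P_{2n})$ there is no condition on supports. Fix an integer $L\ge2/c$, and apply $(P_{2n})$ with $\gamma=(5/4)^{1/L}$ to $f$, then to the remainder $f-\dbar u$, and so on, $L$ times. All remainders have the same $\dbar$ as $f$. We obtain $u$ with
$$
|u|_{\epsilon'}\le C\left(|f|_\epsilon+|\dbar f|_\epsilon\right),\qquad|f-\dbar u|_{\epsilon'}\le C\left(e^{-2\lambda}|f|_\epsilon+|\dbar f|_\epsilon\right).
$$
Since $\Theta^{-1}\le e^{-\lambda|z|^2}\le1$ on $K_\epsilon$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:yes}]
(i) Extend $f$ smoothly to $\C^n$. Then $\dbar f$ vanishes to infinite order on $K$, so $\|\dbar f\|_\epsilon=O(\epsilon^m)$ for every $m$. Fix a small $\epsilon_0$ with $\|\dbar f\|_\epsilon\le\epsilon^2$ for $\epsilon\le\epsilon_0$, and put $\epsilon_{k+1}:=\epsilon_k^{5/4}$. Multiplying $f$ by a small constant, we may assume $\|f\|_{\epsilon_0}\le\epsilon_0$. Choose $1=m_0\le m_1\le\cdots$ tending to infinity so slowly that $m_{k+1}\le\frac{11}{10}m_k$ and
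$$
\|\dbar f\|_{\epsilon_k}\le E_k^2,\qquad E_k:=\epsilon_k^{m_k}.
$$
Put $f_0:=f$. Suppose that $f_k$ is given on $K_{\epsilon_k}$, with $\dbar f_k=\dbar f$ and $\|f_k\|_{\epsilon_k}\le E_k$. Lemma \ref{lem:approx} with $\Theta=E_k^{-1/2}$ gives $u_k$ and $f_{k+1}:=f_k-\dbar u_k$ such that
\begin{equation}\label{eq:newton}
\|u_k\|_{\epsilon_{k+1}}\le2CE_k^{1/2},\qquad\|f_{k+1}\|_{\epsilon_{k+1}}\le2CE_k^{3/2}\le E_k^{11/8}\le E_{k+1}.
\end{equation}
So the induction continues.

It remains to smooth the series $\sum u_k$. Let $\Phi$ be the radial fundamental solution of $\sum\partial^2/\partial z_j\partial\bar z_j$. Put $\chi_k(z):=\chi(z/\epsilon_{k+1})$, where now $\chi$ is smooth, equal to $1$ near $0$ and supported in $B(0,1/2)$. With $\iota_j$ the contraction by $\partial/\partial\bar z_j$, define
$$
H_kg:=\sum_j\Big(\chi_k\frac{\partial\Phi}{\partial z_j}\Big)*\iota_jg,\qquad S_kg:=-\Big(\sum_j\frac{\partial\chi_k}{\partial\bar z_j}\frac{\partial\Phi}{\partial z_j}\Big)*g .
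$$
Then $\dbar H_k+H_k\dbar=\mathrm{Id}-S_k$. Extend $u_k$ and $f_{k+1}$ by zero outside $K_{\epsilon_{k+1}}$, and put
$$
U_0:=H_0f,\qquad U_{k+1}:=U_k+S_ku_k+(H_{k+1}-H_k)f_{k+1}.
$$
By induction on $k$,
\begin{equation}\label{eq:homotopy}
f=\dbar U_k+S_kf_k+H_k\dbar f\quad\text{on }\Omega .
\end{equation}
The kernels of $S_k$ and $H_{k+1}-H_k$ are smooth, and for each $m$ their $C^m$ norms are bounded by a fixed power of $1/\epsilon_k$. By \eqref{eq:newton} and $m_k\to\infty$, the sequence $U_k$ converges in $C^\infty(\C^n)$. The last two terms of \eqref{eq:homotopy} tend to zero uniformly on $\Omega$. This proves (i).

(ii) The equation $\sum f_jg_j=1$ has the solution $f_j=\bar g_j/|g|^2$ in $C^\infty(\overline\Omega)$. Since (i) holds in all degrees, the Koszul complex argument of \cite{Hor67} corrects it to a solution in $A^\infty(\Omega)$.

(iii) Let $B_1\subset B_2$ be balls with $B_1\subset\Omega$ and $B_2\not\subset\Omega$. Since $\Omega$ is the interior of its closure, $B_2$ contains a point $\zeta\notin\overline\Omega$. By (ii), $\sum(z_j-\zeta_j)f_j=1$ with $f_j\in A^\infty(\Omega)$, and the $f_j|_{B_1}$ cannot all extend to $B_2$. So the set of $f$ for which $f|_{B_1}$ has an extension to $B_2$ bounded by $k$ is closed and has empty interior in the Fr\'echet space $A^\infty(\Omega)$. Let $k$ run over the positive integers, and $B_1,B_2$ over the balls with rational centres and radii. By Baire's theorem some $f$ lies in none of these sets, and $\Omega$ is its domain of existence.
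\end{proof}

\begin{thebibliography}{99}

\bibitem{Cat} D.~Catlin, \emph{Boundary behavior of holomorphic functions on pseudoconvex domains}, J. Differential Geom. \textbf{15} (1980), 605--625.

\bibitem{Chen17} B.-Y.~Chen, \emph{Bergman kernel and hyperconvexity index}, Anal. PDE \textbf{10} (2017), 1429--1454.

\bibitem{Chen} B.-Y.~Chen, \emph{Every bounded pseudoconvex domain with H\"older boundary is hyperconvex}, Bull. Lond. Math. Soc. \textbf{53} (2021), 1009--1015.

\bibitem{Dem} J.-P.~Demailly, \emph{Mesures de Monge--Amp\`ere et mesures pluriharmoniques}, Math. Z. \textbf{194} (1987), 519--564.

\bibitem{DF} K.~Diederich and J.~E.~Forn\ae ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. \textbf{39} (1977), 129--141.

\bibitem{DFworm} K.~Diederich and J.~E.~Forn\ae ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

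\bibitem{Duf} A.~Dufresnoy, \emph{Sur l'op\'erateur $d''$ et les fonctions diff\'erentiables au sens de Whitney}, Ann. Inst. Fourier \textbf{29} (1979), 229--238.

\bibitem{HS} M.~Hakim and N.~Sibony, \emph{Spectre de $A(\overline\Omega)$ pour les domaines born\'es faiblement pseudoconvexes r\'eguliers}, J. Funct. Anal. \textbf{37} (1980), 127--135.

\bibitem{Har} P.~S.~Harrington, \emph{The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries}, Math. Res. Lett. \textbf{15} (2008), 485--490.

\bibitem{Harz} T.~Harz, \emph{An answer to ``Hyperconvexity of pseudoconvex domains with continuous boundaries'' by X.~Wang and C.~Yang}, arXiv:2611.33755.

\bibitem{Hor67} L.~H\"ormander, \emph{Generators for some rings of analytic functions}, Bull. Amer. Math. Soc. \textbf{73} (1967), 943--949.

\bibitem{Hor} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

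\bibitem{KR} N.~Kerzman and J.-P.~Rosay, \emph{Fonctions plurisousharmoniques d'exhaustion born\'ees et domaines taut}, Math. Ann. \textbf{257} (1981), 171--184.

\bibitem{Kohn} J.~J.~Kohn, \emph{Global regularity for $\dbar$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem{Kohn2} J.~J.~Kohn, \emph{Methods of partial differential equations in complex analysis}, Proc. Sympos. Pure Math. \textbf{30}, Part 1, Amer. Math. Soc., 1977, 215--237.

\bibitem{MS} J.~Michel and M.-C.~Shaw, \emph{The $\dbar$ problem on domains with piecewise smooth boundaries with applications}, Trans. Amer. Math. Soc. \textbf{351} (1999), 4365--4380.

\bibitem{Sib} N.~Sibony, \emph{Prolongement des fonctions holomorphes born\'ees et m\'etrique de Carath\'eodory}, Invent. Math. \textbf{29} (1975), 205--230.

\bibitem{Stein} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.

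\bibitem{WY} X.~Wang and C.~Yang, \emph{Hyperconvexity of pseudoconvex domains with continuous boundaries}, arXiv:2611.30768.

\end{thebibliography}
\end{document}
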